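# Nonlinear stability of multidimensional viscous detonations, uniformly in the ZND limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since Erpenbeck's work of the 1960s, the stability of a planar detonation has been judged by normal modes of the inviscid ZND model. In several space dimensions it has remained unclear what such calculations, or their viscous counterparts, imply for the nonlinear equations. We prove two theorems for the reactive Navier–Stokes equations of an ideal gas in dimensions two and three. First, every spectrally stable strong detonation is nonlinearly asymptotically stable under small $H^3$ perturbations. There is no localization hypothesis, and no restriction on amplitude, heat release or viscosity. Second, for profiles of Erpenbeck's types D and I, his inviscid stability condition and spectral stability of the inert shock layer imply nonlinear stability at all small viscosities, with constants independent of viscosity.

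Both theorems are deduced from one weighted resolvent bound. The main difficulty is to keep this bound uniform at frequencies for which sound waves have a turning point in the reaction zone or at its far end. We take the reactant fraction as coordinate, which makes the zone compact, and construct multipliers along acoustic rays.

# Part 1. Introduction

A polytropic gas undergoing a one-step reaction is governed by the reactive Navier–Stokes (rNS) equations. We use coordinates $(x,y)\in\mathbb R\times\mathbb R^{d-1}$, $d=2$ or $3$. The unknown $W=(\rho,\mathbf u,T,z)$ consists of density, velocity, temperature and reactant fraction, and has $n=d+3$ components. The equations are
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\\
&\partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=\operatorname{div}\mathbb S,\\
&\partial_t(\rho E)+\operatorname{div}((\rho E+p)\mathbf u)=\operatorname{div}(\mathbb S\mathbf u+\kappa\nabla T)+\varepsilon q\rho\varphi z,\\
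&\partial_t(\rho z)+\operatorname{div}(\rho z\mathbf u)=D\Delta z-\varepsilon\rho\varphi z .
\end{aligned}\tag{0.1}
$$
Here $p=(\gamma-1)\rho T$, $E=T+|\mathbf u|^2/2$ and $\mathbb S=\mu_1(\nabla\mathbf u+\nabla\mathbf u^t)+\mu_2(\operatorname{div}\mathbf u)I$. We write $u$ for the $x$-velocity and $c=(\gamma p/\rho)^{1/2}$ for the sound speed.

The unit of length is the shock thickness, so the reaction zone has length of order $1/\varepsilon$. In the variables $\varepsilon(t,x,y)$ the parameter $\varepsilon$ multiplies the transport terms instead, and $\varepsilon=0$ gives the Zeldovich–von Neumann–Döring (ZND) model. We abbreviate (0.1) as
$$\partial_tF_0(W)+\sum_j\partial_jF_j(W)=\sum_{j,k}\partial_j(B_{jk}(W)\partial_kW)+\varepsilon R(W).$$

Erpenbeck [E1] reduced the normal mode problem for a ZND detonation to the zeros of a stability function. In [E2] he classified profiles by the behavior of $c^2-u^2$, which decreases behind the shock for type D and increases for type I. Lafitte, Williams and Zumbrun proved his high-frequency instability criterion in [LWZ1]. In [LWZ2] they proved that type D profiles have no unstable zeros outside a bounded set of frequencies. The latter paper closes with two problems for rNS in several dimensions: to connect its stability theory with that of ZND, and to pass from spectral to nonlinear statements. In one dimension these steps were taken by Zumbrun [Z1] and by Texier and Zumbrun [TZ], following [LRTZ]. In this paper we pass from Erpenbeck's function to nonlinear stability in dimensions two and three.

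Let $\bar W(x)$ be a steady planar solution and put $A_j=dF_j(\bar W)$. By rotational symmetry the transverse wave vector may be taken along the first $y$-axis. Normal modes of frequency $\zeta=(\lambda,\xi)\in\mathbb C\times\mathbb R$ then solve $\mathcal L(\zeta)U=0$, where, with $\partial_1=d/dx$, $\partial_2=i\xi$, $\partial_3=0$,
$$\mathcal L(\zeta)U=\lambda A_0U+\sum_j\partial_j\big(A_jU-dB_{j1}(U)\bar W'\big)-\sum_{j,k}\partial_j(B_{jk}\partial_kU)-\varepsilon\,dR\,U. \tag{0.2}$$
We call $\zeta$ an *eigenfrequency* if there is a nontrivial exponentially decaying solution. Translation invariance gives $\mathcal L(0)\bar W'=0$.

A ZND profile equals a supersonic state $W_-$ for $s=\varepsilon x<0$. At $s=0$ it jumps to the von Neumann state $W_N$, and it then relaxes to the burnt state $W_+$. Let $\vartheta^0(s,\zeta)$ be the solution of
$$A_1^t\vartheta_s=(\lambda A_0+i\xi A_2-dR)^t\vartheta,\qquad s\ge0, \tag{0.3}$$
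that decays when $\Re\lambda>0$. It is unique up to a factor, and extends by continuity to $\Re\lambda=0$. In the form given in [CJLW], Erpenbeck's function is
$$\mathcal V(\zeta)=\vartheta^0(0,\zeta)\cdot\big(\lambda[F_0]+i\xi[F_2]-R(W_N)\big), \tag{0.4}$$
where brackets denote the jump from $W_-$ to $W_N$.

**Notation.** The dot product and $\langle f,g\rangle=\int f\cdot g\,dx$ are bilinear, and $\|\cdot\|$ is the $L^2$ norm. The subscript $*$ deletes the first component of a vector. Mixed norms $L^pL^q$ and $L^pH^k$ list time first.

## 1. Assumptions

**Assumption 1.1.** The constants satisfy $\gamma>1$, $\mu_1,\kappa,D>0$, $\mu_1+\mu_2\ge0$ and $q\ge0$. The rate $\varphi(\rho,T)\ge0$ is smooth. It vanishes near $W_-$, and $\varphi_+:=\varphi(W_+)>0$. The end states have no transverse velocity, and $z_-=1$, $z_+=0$, $u_->c_-$, $0<u_+<c_+$.

This allows Arrhenius kinetics with an ignition cutoff. A *strong detonation* is a smooth steady planar solution of (0.1), without transverse velocity and with $\bar\rho,\bar T>0$, that tends exponentially to $W_\pm$ together with all its derivatives. Its mass flux $m=\bar\rho\bar u>0$ is constant.

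**Definition 1.2.** A strong detonation is *spectrally stable* if it has no eigenfrequency $\zeta\neq0$ with $\Re\lambda\ge0$, and the exponentially decaying solutions of $\mathcal L(0)U=0$ are the multiples of $\bar W'$.

The next three assumptions are used only for the ZND limit.

**Assumption 1.3.** There is a ZND profile whose reaction zone is a curve $\mathcal P(z)$, $0\le z\le1$, from $\mathcal P(1)=W_N$ to $\mathcal P(0)=W_+$, on which $u<c$ and $\varphi>0$. Along it $e:=c^2-u^2$ satisfies either $e_z>0$ on $[0,1]$ (type D) or $e_z<0$ on $[0,1]$ (type I).

For $q>0$, the steady conservation laws show that type D means $(\gamma+2)u^2>c^2$ at $W_N$, and type I means $(\gamma+2)u^2<c^2$ at $W_+$.

**Assumption 1.4 (Erpenbeck's condition).** $\mathcal V(\zeta)\neq0$ for $\Re\lambda\ge0$, $\zeta\ne0$. For type I we also require
$$\liminf_{|\zeta|\to\infty,\ \Re\lambda>0}\ \frac{|\mathcal V(\zeta)|}{|\zeta|\,|\vartheta^0(0,\zeta)|}>0. \tag{1.1}$$

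For type D with analytic rate, [LWZ2] shows that only a bounded set of frequencies needs checking.

**Assumption 1.5.** The inert Navier–Stokes profile $\hat W$ joining $W_-$ to $W_N$, which exists by [Gi], has no eigenfrequency $\zeta\ne0$ with $\Re\lambda\ge0$.

Under Assumption 1.3, for small $\varepsilon$ there is a strong detonation $\bar W^\varepsilon$ composed of the layer $\hat W$ and the ZND reaction zone [GS, W]. Its structure is recalled in Section 15.

## 2. Main results

Let $\Pi$ be the Fourier projection in $y$ onto $|\xi|\le1$. We consider data
$$W_0(x+\psi_0(y),y)=\bar W(x)+V_0(x,y),\qquad V_0\in H^3(\mathbb R^d),\quad \psi_0=\Pi\psi_0\in L^2(\mathbb R^{d-1}),$$
and measure their size by $\delta=\|V_0\|_{H^3}+\||\nabla_y|^{1/2}\psi_0\|$. The choice $\psi_0=0$ gives an arbitrary $H^3$ perturbation.

**Definition 2.1.** $\bar W$ is *nonlinearly stable with constants* $\delta_0,C_0$ if the following holds whenever $\delta\le\delta_0$. The solution of (0.1) exists for all $t\ge0$, with $W-\bar W\in C([0,\infty);H^3)$. It can be written as $W(t,x+\psi(t,y),y)=\bar W(x)+V(t,x,y)$, where
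$$\sup_{t\ge0}\Big(\|V\|_{H^3}^2+\||\nabla_y|^{1/2}\psi\|^2\Big)+\int_0^\infty\Big(\|\nabla V\|_{H^2}^2+\|\nabla_{t,y}\psi\|^2\Big)dt\le C_0\delta^2. \tag{2.1}$$
Moreover $\|V\|_{L^\infty}+\|\nabla_{t,y}\psi\|_{L^\infty}\to0$ as $t\to\infty$. When $d=3$, also $\|\psi\|_{L^\infty}\to0$.

**Theorem 2.2.** *Let $d=2$ or $3$. Under Assumption 1.1, every spectrally stable strong detonation is nonlinearly stable.*

**Theorem 2.3.** *Let $d=2$ or $3$. Under Assumptions 1.1 and 1.3–1.5 there are $\varepsilon_0,\delta_0,C_0>0$ such that, for every $0<\varepsilon\le\varepsilon_0$, the wave $\bar W^\varepsilon$ is nonlinearly stable with constants $\delta_0,C_0$.*

In units where the reaction length is one and the viscosity is $\varepsilon$, the norm of $V_0$ becomes $\sum_{|\alpha|\le3}\varepsilon^{|\alpha|-d/2}\|\partial^\alpha V_0\|$. Theorem 2.3 says that in this norm the basin of attraction does not shrink, and transient amplification stays bounded, as viscosity tends to zero.

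The proofs have a common plan. An energy estimate controls the perturbation up to an error localized in the shock layer and the reaction zone. To bound that error, we subtract the solution of a problem with artificial damping in the same region. The remainder has localized forcing, so it suffices to estimate the resolvent between weighted spaces (Proposition 4.1). Part 2 derives both theorems from that estimate, and Part 3 proves it. The longer computations are in Parts 4 and 5.

## 3. Discussion and open problems

As far as we know, Theorem 2.2 is the first nonlinear asymptotic stability theorem for viscous detonations in several dimensions. The closest earlier results are the one-dimensional theorems of [TZ, Z1] and the theory of inert planar shocks in [Z2, GMWZ1], where perturbations are localized, for instance in $L^1\cap H^s$. See [HX] for recent work on inert shocks in $\mathbb R^3$. The low-frequency behavior of the multidimensional stability functions was studied in [JLW].

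Several devices are borrowed:

- Subtracting a dissipative problem to handle initial data goes back to Rauch [R].
- An auxiliary evolution law for the front appears in [GMWZ2] and, in another form, in [KV].
- The energy estimates use Kawashima's cross terms [K] and Goodman's weights [Go].
- The multipliers of Section 11 are of Morawetz type [Mo].
- The balance between shock reflection and amplification along a trapped ray is Erpenbeck's mechanism [E2, LWZ1].
- Lemma 7.2 verifies the condition of Erpenbeck and Majda [M] for these discontinuities.

The spectral hypotheses are not verified here. Assumption 1.5 is supported numerically, for monatomic and diatomic gases over a wide range of amplitudes, by [HLZ]. Parameter ranges in which the ZND wave is stable are found by asymptotic and numerical methods in [SS].

Three questions remain. Theorem 2.3 omits profiles for which $c^2-u^2$ has an interior maximum, although Theorem 2.2 applies to them. We give no decay rates for localized data. Finally, the admissible perturbations on the scale of the reaction zone shrink with $\varepsilon$, so we obtain no nonlinear statement for the ZND equations themselves.

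# Part 2. From a resolvent bound to nonlinear stability

## 4. The weight and the resolvent bound

We treat the two theorems together, with all constants independent of $\varepsilon$. For Theorem 2.2 we absorb $\varepsilon$ into $\varphi$, so that $\varepsilon=1$, and take $\beta=\theta$ small. For Theorem 2.3, $\theta$ is small and fixed, and $\beta$ is the decay rate in Proposition 15.1. In both cases $4\theta$ is smaller than the exponential rates in the shock layer.

Let $\sigma_0$ be a smooth nondecreasing function, equal to $0$ for $x\le1$ and to $1$ for $x\ge2$. With $x_1$ a large constant, put
$$\chi(x)=e^{-\theta\sqrt{1+x^2}}+\varepsilon\sigma_0(x)e^{-\beta\varepsilon x},\qquad \sigma(x)=\sigma_0(\varepsilon x/x_1).$$
We write $O(\chi)$ for a coefficient bounded by $C\chi$ together with as many derivatives as we use. In both settings the following hold.

- $\int\chi\le C$, $\chi=O(\chi)$, $\bar W'=O(\chi)$, and $\chi(x)\le Ce^{\theta|x-x'|}\chi(x')$.
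- For $x\le-C$, $\varphi$ vanishes on a fixed neighborhood of $\bar W(x)$. For $x\ge-C$, both $\varepsilon(\bar W-W_+)$ and $\varepsilon(1-\sigma)$ are $O(\chi)$.
- For $x\ge x_1/\varepsilon$,
$$\chi\asymp\varepsilon e^{-\beta\varepsilon x},\qquad m\beta+D\varepsilon\beta^2\le\tfrac32\bar\rho\varphi_+. \tag{4.1}$$

Fix a real vector function $\ell(x)$, bounded and supported in a fixed compact interval, with $\langle\ell,\bar W'\rangle=-1$.

**Proposition 4.1.** *Assume the hypotheses of Theorem 2.2 or 2.3, and fix $r_0>0$. There is a constant $C$ such that, for $\Re\lambda>0$, $|\zeta|\le r_0$, and (in the second case) $\varepsilon$ small,*
$$\|\chi^{1/2}\Theta\|\le C\Big(\|\chi^{-1/2}g\|+|\zeta|^{-1}|\langle g,\bar W'\rangle|\Big),\qquad g=\mathcal L(\zeta)^t\Theta, \tag{4.2}$$
*for all $\Theta\in H^1(\mathbb R)$ with $\Theta_*\in H^2(\mathbb R)$.*

## 5. Linear estimates

Write the linearization of (0.1) as $V_t=LV$, with $V=(V_\rho,V_{\mathbf u},V_T,V_z)$. Then $\mathcal L=A_0(\lambda-L_\xi)$, where $L_\xi$ is the Fourier transform of $L$ in $y$. Define the damped system $V_t=L^0V$ by
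$$
\begin{aligned}
&\mathsf DV_\rho+\bar\rho\operatorname{div}V_{\mathbf u}=0,\\
&\bar\rho\,\mathsf DV_{\mathbf u}+\bar p_\rho\nabla V_\rho+\bar p_T\nabla V_T=\operatorname{div}\mathbb S(V_{\mathbf u}),\\
&\bar\rho\,\mathsf DV_T+\bar p\operatorname{div}V_{\mathbf u}=\kappa\Delta V_T+\varepsilon q\varphi_+\bar\rho\sigma V_z,\\
&\bar\rho\,\mathsf DV_z=D\Delta V_z-\varepsilon\varphi_+\bar\rho\sigma V_z,
\end{aligned}\tag{5.1}
$$
where $\mathsf D=\partial_t+\bar u\partial_x+K_0\chi$ and $K_0$ is a large constant. By Section 4,
$$(L-L^0)V=O(\chi)V+O(\chi)\nabla V_{\mathbf u}, \tag{5.2}$$
and the last term occurs only in the temperature equation.

On a time interval $[0,t_*]$, and for $k\ge1$, set
$$
\begin{gathered}
\mathcal D_0=\|\nabla V_*\|^2+\|\chi^{1/2}V\|^2+\varepsilon\|\sigma^{1/2}V_z\|^2,\qquad
\mathcal D_k=\mathcal D_0+\|\nabla V_\rho\|^2_{H^{k-1}}+\|\nabla V_*\|^2_{H^k},\\
\|V\|_{X^k}^2=\sup_t\|V\|_{H^k}^2+\int\mathcal D_k\,dt,\qquad Y=L^1L^2+L^{4/3}L^{4/3}+\chi^{1/2}L^2L^2,\\
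\|f\|_{Y^k}=\|f\|_Y+\|f_\rho\|_{L^2H^k}+\|f_*\|_{L^2H^{k-1}}.
\end{gathered}
$$
For $d=2,3$ we have $\|V\|_{L^4}^2\le C\|V\|_{H^1}\|\nabla V\|$. Hence
$$\|V\|_{L^4L^4}\le C\|V\|_{X^1},\qquad \iint|f||V|\le C\|f\|_Y\|V\|_{X^1}. \tag{5.3}$$
This inequality takes the place of a localization hypothesis. No constant below depends on $t_*$.

**Proposition 5.1.** (a) *If $V_t=L^0V+f$, then $\|V\|_{X^1}\le C(\|V(0)\|_{H^1}+\|f\|_{Y^1})$.*

(b) *Suppose $V_t=LV+f-(\mathbf b\cdot\nabla V_\rho,0)$, with $\mathbf b$ small in $L^\infty(H^3+W^{3,\infty})$. Then*
$$\|V\|_{X^3}\le C\big(\|V(0)\|_{H^3}+\|f\|_{Y^3}+\|\mathbf b\cdot\nabla V_\rho\|_Y+\|\chi^{1/2}V\|_{L^2L^2}\big).$$

(c) *There is $r_0$ such that, if $(\lambda-L_\xi)U=G$ with $\Re\lambda>0$ and $|\zeta|\ge r_0$, then $|\zeta|\|U\|\le C(\|G\|+\|\nabla G_\rho\|)$, where $\nabla=(\partial_x,i\xi)$.*

The proof is in Section 12.

**Corollary 5.2.** *For $\Re\lambda>0$ the operator $\lambda-L_\xi$ is invertible, and $U=(\lambda-L_\xi)^{-1}G$ satisfies*
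$$\|\chi^{1/2}(U+\langle\ell,U\rangle\bar W')\|+|\zeta||\langle\ell,U\rangle|\le C\big(\|\chi^{-1/2}G\|+\|\nabla G_\rho\|\big). \tag{5.4}$$

*Proof.* The operator is Fredholm of index zero (Section 7). For $|\zeta|\ge r_0$ use Proposition 5.1(c). For $|\zeta|\le r_0$, (4.2) shows that the transpose is injective, hence invertible. Given $g$, let $\Theta=(\mathcal L^t)^{-1}g$. Then
$$|\langle g,U\rangle|=|\langle\Theta,A_0G\rangle|\le C\|\chi^{1/2}\Theta\|\,\|\chi^{-1/2}G\|.$$
Apply (4.2) first with $g=\ell$. Then apply it with $g=g_0+\langle g_0,\bar W'\rangle\ell$, which is orthogonal to $\bar W'$, and take the supremum over $\|\chi^{-1/2}g_0\|\le1$. ∎

We determine the front by the law
$$\psi_t+|\nabla_y|\psi=\Pi\langle\ell,V\rangle,\qquad\psi(0)=\psi_0. \tag{5.5}$$
Multiplying by $|\nabla_y|\psi$ gives
$$\sup_t\||\nabla_y|^{1/2}\psi\|+\|\nabla_{t,y}\psi\|_{L^2L^2}\le C\big(\||\nabla_y|^{1/2}\psi_0\|+\|\chi^{1/2}V\|_{L^2L^2}\big). \tag{5.6}$$
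Put $\mathcal M\psi=(\partial_t-L)(\psi\bar W')$. Since $L\bar W'=0$, we have $\mathcal M\psi=O(\chi)\Psi$, where $\Psi=(\nabla_{t,y}\psi,\nabla_y^2\psi)$. Since $\psi=\Pi\psi$, it follows that
$$\|\mathcal M\psi\|_{Y^3}\le C\|\nabla_{t,y}\psi\|_{L^2L^2}. \tag{5.7}$$

**Proposition 5.3 (Local decay).** *If $V_t=LV+\mathcal M\psi+f$ and (5.5) holds, then*
$$\|\chi^{1/2}V\|_{L^2L^2}\le C\big(\|V(0)\|_{H^1}+\||\nabla_y|^{1/2}\psi_0\|+\|f\|_{Y^1}\big).$$

*Proof.* **1.** Let $\psi^0=e^{-t|\nabla_y|}\psi_0$, and solve $V^0_t=L^0V^0+\mathcal M\psi^0+f$ with $V^0(0)=V(0)$. By Proposition 5.1(a) and (5.7), $\|V^0\|_{X^1}$ obeys the asserted bound.

Put $G=(L-L^0)V^0$ and $\mathsf g=\Pi\langle\ell,V^0\rangle$. By (5.2), the $L^2L^2$ norms of $\chi^{-1/2}G$, $\nabla G_\rho$ and $\mathsf g$ are at most $C\|V^0\|_{X^1}$.

**2.** Let $V^1=V-V^0$, $\psi^1=\psi-\psi^0$ and $U=V^1-\psi^1\bar W'$. These vanish at $t=0$, and
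$$U_t=LU+G,\qquad(\partial_t+|\nabla_y|+1)\psi^1=\Pi\langle\ell,U\rangle+\mathsf g .$$
Extend $G$ and $\mathsf g$ by zero for $t>t_*$, and solve for all time. This does not change the solution on $[0,t_*]$.

The solution grows at most exponentially, so we may take Laplace–Fourier transforms for large $\Re\lambda$. For $|\xi|>1$ we get $\hat V^1=\hat U$. For $|\xi|\le1$ we get
$$\hat V^1=\big(\hat U+\langle\ell,\hat U\rangle\bar W'\big)+\frac{\hat{\mathsf g}-(\lambda+|\xi|)\langle\ell,\hat U\rangle}{\lambda+|\xi|+1}\,\bar W'.$$
By Corollary 5.2, $\chi^{1/2}\hat V^1$ extends analytically to $\Re\lambda>0$, with norm at most $C(\|\chi^{-1/2}\hat G\|+\|\nabla\hat G_\rho\|+|\hat{\mathsf g}|)$. The Paley–Wiener and Plancherel theorems now give $\|\chi^{1/2}V^1\|_{L^2L^2}\le C\|V^0\|_{X^1}$. ∎

## 6. The nonlinear argument

*Proof of Theorems 2.2 and 2.3.* **1. The unknowns.** By [K] there is a unique local solution with $W-\bar W\in C_tH^3$ and $\nabla(W-\bar W)_*\in L^2H^3$. It continues as long as $\|W-\bar W\|_{H^3}$ stays bounded and $\rho,T$ stay bounded below.

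Define $\psi$ by (5.5) with $V=W(t,x+\psi,y)-\bar W(x)$. This is an ordinary differential equation in $\Pi L^2$ with Lipschitz right side, so $\psi$ exists as long as $W$ does. Put $\mathcal N=\|V\|_{X^3}+\||\nabla_y|^{1/2}\psi_0\|$, and suppose $\mathcal N$ is small. By (5.5), (5.6) and Bernstein's inequality, $\Psi$ and its $y$-derivatives are bounded by $C\mathcal N$ in $L^2_t$ and in $L^\infty_t$, with values in $L^2_y\cap L^\infty_y$.

**2. The nonlinear terms.** The function $\bar W+V$ solves (0.1) with $\partial_t$ and $\nabla_y$ replaced by $\partial_t-\psi_t\partial_x$ and $\nabla_y-\nabla_y\psi\,\partial_x$. Hence
$$V_t=LV+\mathcal M\psi+f-(\mathbf b\cdot\nabla V_\rho,0),$$
where $\mathbf b=V_{\mathbf u}-\big(\psi_t+(0,\nabla_y\psi)\cdot V_{\mathbf u}\big)e_1$. The term $f$ is a finite sum of products $\mathsf c\,\mathsf A\,\mathsf B$, where:

- $\mathsf c(x,V,\Psi)$ is smooth with bounded derivatives;
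- $\mathsf A$ is a component of $V$, $\Psi$ or $\nabla V_{\mathbf u}$;
- $\mathsf B$ is a component of $\nabla V$, $\nabla^2V_*$, $O(\chi)V$, $O(\chi)\Psi$ or $\varepsilon\sigma V_z$.

In $f_\rho$, the factor $\mathsf A$ comes from $V$ or $\Psi$, and $\mathsf B$ comes from $\nabla V_*$, $O(\chi)V$ or $O(\chi)\Psi$.

For the reaction this form is seen as follows. Its nonlinear part is $\varepsilon(\varphi(\bar W+V)-\varphi(\bar W))V_z+\varepsilon\bar z\,O(|V|^2)$. This vanishes for $x\le-C$, and elsewhere $\varepsilon\bar z$ and $\varepsilon(1-\sigma)$ are $O(\chi)$.

Every $\mathsf B$ is bounded by $C\mathcal N$ in $L^2H^2$, and those occurring in $f_\rho$ are so bounded in $L^2H^3$. As $H^2$ and $H^3$ are algebras,
$$\|f_*\|_{L^2H^2}+\|f_\rho\|_{L^2H^3}+\|\mathbf b\cdot\nabla V_\rho\|_{L^2H^2}\le C\mathcal N^2 .$$
If $\mathsf A$ comes from $V$, the product is $O(\mathcal N^2)$ in $L^{4/3}L^{4/3}$, by (5.3). Otherwise $\mathsf A$ is $O(\mathcal N)$ in $L^2L^\infty$, and the product is $O(\mathcal N^2)$ in $L^1L^2$. The same applies to $\mathbf b\cdot\nabla V_\rho$. Thus
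$$\|f\|_{Y^3}+\|(\mathbf b\cdot\nabla V_\rho,0)\|_{Y^1}\le C\mathcal N^2.$$

**3. Closing the estimate.** Proposition 5.3 gives $\|\chi^{1/2}V\|_{L^2L^2}\le C(\delta+\mathcal N^2)$. By (5.6) and (5.7), $\|\mathcal M\psi\|_{Y^3}$ obeys the same bound. Proposition 5.1(b) then yields $\mathcal N\le C(\delta+\mathcal N^2)$.

By continuity in $t_*$, we have $\mathcal N\le2C\delta$ if $\delta$ is small. Since $\|\psi(t)\|\le\|\psi_0\|+C\delta t^{1/2}$, the norm $\|W-\bar W\|_{H^3}$ stays bounded on bounded time intervals. So the solution is global, and (2.1) holds.

**4. Decay.** The equations bound $V_t$ in $H^1$. Thus $\|\nabla V\|$, $\|\langle\ell,V\rangle\|$ and $\|\nabla_y\psi\|$ are Lipschitz and square integrable in $t$, and therefore tend to zero. It follows that $V\to0$ in $L^4$, and by interpolation with $H^3$ in $L^\infty$. By (5.5) and Bernstein's inequality, $\nabla_{t,y}\psi\to0$ in $L^\infty$.

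If $d=3$, (2.1) bounds $\psi$ in $L^4(\mathbb R^2)$. Interpolation with $\|\nabla_y\psi\|_{L^\infty}$ gives $\|\psi\|_{L^\infty}\to0$. ∎

# Part 3. The resolvent bound

## 7. The transposed system

The matrices $B_{jk}$ have zero first row and column and do not depend on $\rho$. The remaining block of $B_{11}$ is invertible, and $\bar u>0$. So $\mathcal L^t\Theta=g$ is equivalent to a system of size $2n-1$,
$$X'=\mathbb A(\bar W,\bar W',\zeta,\varepsilon)X+\mathbb Bg,\qquad X=(\Theta,\Theta_*'), \tag{7.1}$$
with $\mathbb A$ smooth and $\mathbb B$ bounded. When $\zeta=0$ and the reaction is dropped, only derivatives of $\Theta$ occur in $\mathcal L^t\Theta$. In that case the first block column of $\mathbb A$ vanishes, and $\Theta_*'$ satisfies a closed equation $\Theta_*''=\mathsf N\Theta_*'$.

Write $r=|\zeta|$. For a unit frequency $\omega=(\omega_0,\omega_1)$ with $\Re\omega_0\ge0$ and a subsonic state, the Euler equations have the acoustic exponents
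$$\mu_\pm=\frac{-u\omega_0\pm c\,\mathsf s}{e},\qquad \mathsf s=\sqrt{\omega_0^2+e\omega_1^2}.$$
Here $\Re\mathsf s>0$ for $\Re\omega_0>0$, and $\mathsf s$ is extended by continuity. The other exponents equal $\omega_0/u$. Let $\mathbf t(\omega)$ be the left null vector of the gas-dynamical symbol $\omega_0A_0-\mu_-A_1+i\omega_1A_2$; see (14.3).

**Lemma 7.1.** *Consider $\mathbb A$ at a constant state with $u>0$, either without reaction or at $W_+$ with reaction.*

(a) *For $\Re\lambda\ge0$, $\zeta\ne0$, it has no imaginary eigenvalue, and the dimension of its stable subspace is the same for all these states.*

(b) *At $\zeta=0$ without reaction, $0$ is a semisimple eigenvalue of multiplicity $n$, and there is no other imaginary eigenvalue when $u\neq c$. The others are all stable if $u>c$, and exactly one is unstable if $u<c$. At $W_+$ with reaction, $0$ is semisimple of multiplicity $n-1$, two eigenvalues are unstable, and the rest are stable.*

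(c) *Let $u<c$, $\Re\lambda>0$, $\zeta\to0$ and $\zeta/r\to\omega$. Exactly one of the eigenvalues tending to $0$ is stable. It equals $r\mu_-(\omega)+o(r)$, and the gas components of its eigenvector tend in direction to $\mathbf t(\omega)$.*

At $W_+$ the system is triangular. The gas components of $\Theta$ solve the inert equations, and the line spanned by the last coordinate vector $e_z$ is invariant.

Let $\mathbf t_N$ be $\mathbf t$ at $W_N$, completed by the $z$-component $0$. Let $\mathbf t_+$ be $\mathbf t$ at $W_+$, completed by the $z$-component $q\,\mathbf t_E$, where $\mathbf t_E$ is the energy component. Then $dR^t\,\mathbf t_+=0$ at every state. Let $\mathbf j_N(\omega)$ and $\mathbf j_+(\omega)$ be the jumps of $\omega_0F_0+i\omega_1F_2$ from $W_-$ to $W_N$ and to $W_+$.

**Lemma 7.2.** *For every $\omega$, we have $\mathbf t_+\cdot\mathbf j_+\ne0$ and $\mathbf t_N\cdot\mathbf j_N\neq0$.*

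Both lemmas are proved in Section 14.

Green's identity gives a nondegenerate pairing, constant in $x$, between solutions of $\mathcal LU=0$ and of $\mathcal L^t\Theta=0$. By Lemma 7.1(a), $\mathcal L(\zeta)$ is therefore Fredholm of index zero for $\Re\lambda\ge0$, $\zeta\ne0$. In particular, $\mathcal L$ and $\mathcal L^t$ have the same eigenfrequencies there.

We prove Proposition 4.1 by contradiction. If it fails, there is a sequence, with $\varepsilon\to0$ in the case of Theorem 2.3, along which
$$\|\chi^{1/2}\Theta\|=1,\qquad\|\chi^{-1/2}g\|\to0,\qquad r^{-1}\langle g,\bar W'\rangle\to0 . \tag{7.2}$$
We suppress the index and pass to subsequences freely. So we may assume that $\zeta$ converges and that $\omega':=\zeta/r\to\omega$.

Since $|\Theta_*''|\le C(|X|+|g|)$, interpolation on short intervals gives $\|\chi^{1/2}X\|\le C$. Hence $X$ is bounded in $H^1_{\rm loc}$, and converges locally uniformly to a solution of the limiting homogeneous equation.

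Subtracting $\mathcal L(0)\bar W'=0$ from $\mathcal L(\zeta)\bar W'$ gives
$$\mathcal L(\zeta)\bar W'=r\,\Xi'+O(r^2)\bar W',\qquad \Xi=\omega_0'F_0(\bar W)+i\omega_1'F_2(\bar W)-i\omega_1'(B_{12}+B_{21})\bar W'. \tag{7.3}$$
Since $\langle\Theta,\mathcal L\bar W'\rangle=\langle g,\bar W'\rangle$, we obtain
$$\langle\Theta,\Xi'\rangle\to0\quad\text{if }\zeta\to0. \tag{7.4}$$

**Lemma 7.3.** *Along the sequence (7.2), $\zeta\to0$.*

*Proof.* Suppose the limit of $\zeta$ is nonzero. By Lemma 7.1(a) and Theorem 16.1, (7.1) has uniform exponential dichotomies on both half-lines. For $\bar W^\varepsilon$ this uses Proposition 15.1: for large $x$, $\mathbb A$ is close to the inert matrix at the slowly varying state $\mathcal P(Z(\varepsilon x))$.

Hence $\|X\|_{H^1}\le C(|X(0)|+\|g\|)$. By (7.2), the limit of $X$ is a nonzero $H^1$ solution, so the limiting frequency is an eigenfrequency.

For Theorem 2.2 this contradicts spectral stability. For Theorem 2.3 it is an eigenfrequency of $\hat W$ with a passive reactant. The reactant component solves $\lambda\hat\rho U_z+mU_z'=D(U_z''-\xi^2U_z)$, and vanishes by multiplication with $\overline{U_z}$. This contradicts Assumption 1.5. ∎

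## 8. A fixed detonation

*Proof of Proposition 4.1 under the hypotheses of Theorem 2.2.* **1.** On each half-line, conjugate (7.1) to its constant-coefficient limit by Theorem 16.2. By Lemma 7.1(b), the limit splits into a hyperbolic block and a block of size $O(r)$.

Solve the first block by its dichotomy, and the second by integration from infinity. This gives a particular solution of size $o(1)e^{-\theta|x|/4}$. What remains is a decaying homogeneous solution. On $x\ge0$ it consists of uniformly decaying modes and a bounded multiple of the slow mode of Lemma 7.1(c).

Thus $|X(x)|\le Ce^{Cr|x|}$, and by dominated convergence the limit $\Theta^0$ of $\Theta$ satisfies $\|\chi^{1/2}\Theta^0\|=1$. It is a bounded solution of $\mathcal L(0)^t\Theta^0=0$, and $\Theta^0(+\infty)$ is a multiple of $\mathbf t_+(\omega)$.

**2.** By Lemma 7.1(b), the solutions of $\mathcal L(0)U=0$ that decay at $-\infty$ form a space of dimension $n-1$. Those that decay at $+\infty$ form a space of dimension $2$. The two spaces meet in the line spanned by $\bar W'$, so their sum has dimension $n$.

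Bounded solutions of the transposed equation annihilate this sum, so they span at most $n-1$ dimensions. The constant vectors with $\Theta_z=q\Theta_E$ already fill $n-1$ dimensions. Hence $\Theta^0$ is constant, and is a nonzero multiple of $\mathbf t_+(\omega)$.

**3.** Passing to the limit in (7.4) gives $\Theta^0\cdot\mathbf j_+(\omega)=0$. This contradicts Lemma 7.2. ∎

## 9. Removal of the shock layer

For the rest of Part 3 we assume the hypotheses of Theorem 2.3, so that $\varepsilon\to0$ and $r\to0$. By Proposition 15.1, for $x\ge0$ the wave is exponentially close to a slow profile $\mathcal P(Z,\varepsilon)$, where
$$Z_s=-\varsigma(Z,\varepsilon)Z,\qquad s=\varepsilon x,\qquad Z\asymp e^{-\beta s}.$$
Put $\|\vartheta\|_Z^2=\int_0^\infty Z|\vartheta|^2ds$.

Let $\mathbb A^{\rm sl}(Z,\zeta,\varepsilon)$, with blocks $\mathbb A_{ij}$, be $\mathbb A$ evaluated on the slow profile. A graph $\Theta_*'=\mathsf K\Theta$ is invariant under $X'=\mathbb A^{\rm sl}X$ when
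$$\mathsf K'=\mathbb A_{21}+\mathbb A_{22}\mathsf K-\mathsf K\mathbb A_{11}-\mathsf K\mathbb A_{12}\mathsf K,\qquad Z'=-\varepsilon\varsigma Z.$$
At $\zeta=0$, $\varepsilon=0$, the set $\mathsf K=0$ is a curve of equilibria. It is normally hyperbolic because $\mathsf N$ is hyperbolic at subsonic states. Theorem 16.3 gives a solution $\mathsf K(Z,\zeta,\varepsilon)=O(r+\varepsilon)$, with as many derivatives as we need.

On the graph $\Theta'=\mathsf H\Theta$, where $\mathsf H=\mathbb A_{11}+\mathbb A_{12}\mathsf K$. There the viscous terms of $\mathcal L^t\Theta$ are $O((r+\varepsilon)^2)\Theta$, so
$$\mathsf H=A_1^{-t}(\lambda A_0+i\xi A_2-\varepsilon\,dR)^t\big|_{\mathcal P(Z)}+O((r+\varepsilon)^2). \tag{9.1}$$
If $\varepsilon=0$ or $Z=0$, then $\mathsf K$ is an equilibrium, and $\mathsf H$ is the restriction of the constant matrix $\mathbb A^{\rm sl}$ to its $n$ small eigenvalues. On $x\le0$ we define $\mathsf K$ and $\mathsf H$ in this way at $W_-$.

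**Proposition 9.1.** *Along the sequence (7.2), $\Theta$ tends locally uniformly to a constant $\Theta^0$, and $|\Theta(x)|\le Ce^{C(r+\varepsilon)|x|}$. On $x\ge0$ we have $\Theta(x)=\vartheta(\varepsilon x)+o(1)e^{-\theta x/4}$, where $\vartheta\in H^1(0,\infty)$ and*
$$\vartheta_s=\varepsilon^{-1}\mathsf H\vartheta+f,\qquad\|Z^{-1/2}f\|\to0. \tag{9.2}$$

*Proof.* **1.** The limit of $\Theta_*'$ solves $\Theta_*''=\mathsf N(\hat W,\hat W')\Theta_*'$ and is square integrable against $e^{-\theta|x|}$. As $W_-$ is supersonic, every nonzero solution of this equation grows faster than $e^{3\theta|x|}$ as $x\to-\infty$. So the limit is zero, and $\Theta$ tends to a constant.

**2.** On each half-line put $\Upsilon=\Theta_*'-\mathsf K\Theta$. Then
$$\Upsilon'=(\mathsf N+o(1))\Upsilon+F^1,\qquad\Theta'=\mathsf H\Theta+\mathbb A_{12}\Upsilon+F^2,$$
where $\mathsf N$ is evaluated on the slow profile or at $W_-$, and
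$$|F^j|\le C|g|+Ce^{-4\theta|x|}\big(|\Theta_*'|+(r+\varepsilon)|\Theta|\big).$$
By Step 1 and the bound $\|\chi^{1/2}X\|\le C$, we have $\|\chi^{-1/2}F^j\|\to0$ and $\Upsilon(0)\to0$. Theorem 16.1 gives $\|\chi^{-1/2}\Upsilon\|\to0$.

Thus $\Theta'=\mathsf H\Theta+F$ with $\|\chi^{-1/2}F\|\to0$. In particular $\|F\|_{L^1}\to0$, which gives the pointwise bound.

**3.** Let $x_\varepsilon=\theta^{-1}\log(1/\varepsilon)$. Then $\chi\asymp e^{-\theta x}$ on $[0,x_\varepsilon]$, and $\chi\asymp\varepsilon Z$ beyond. Solve $\Theta^{1\prime}=\mathsf H\Theta^1+F$ backward from $\Theta^1(x_\varepsilon)=0$, and extend $\Theta^1$ by zero for $x>x_\varepsilon$. Then $\Theta^1=o(1)e^{-\theta x/4}$. The function $\vartheta=\Theta-\Theta^1$ satisfies (9.2) with $f=\varepsilon^{-1}F\,1_{x>x_\varepsilon}$. ∎

By the normalization in (7.2), we reach a contradiction once we show
$$\Theta^0=0\qquad\text{and}\qquad\|\vartheta\|_Z\to0. \tag{9.3}$$

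## 10. Bounded ZND frequencies

Suppose $\zeta/\varepsilon\to\zeta^0$, possibly with $\zeta^0=0$. By (9.1), $\mathcal G=\mathsf H/\varepsilon$ converges to the matrix of (0.3), and $\mathcal G-\mathcal G_+=O(Z)$, where $\mathcal G_+=\mathcal G|_{Z=0}$.

Choose $0<\eta<\frac12\lim\beta$ so that the limit of $\mathcal G_++\eta$ is hyperbolic. Theorem 16.1 then provides a particular solution of (9.2) of size $o(1)e^{-\eta s}$.

By Lemma 7.1(c), $\mathcal G_+$ has a single stable eigenvalue $\mu$. Its eigenvector $\mathbf v$ converges. Indeed, the gas part tends to $\mathbf t(\omega)$, and the $z$-component is obtained by dividing by $(\mathcal G_+)_{zz}-\mu$, whose real part is at least $\varphi_+/u_+-o(1)$.

The decaying homogeneous solution is $e^{\mu s}\tilde\vartheta$, where
$$\tilde\vartheta(s)=\mathbf v-\int_s^\infty e^{(\mathcal G_+-\mu)(s-s')}(\mathcal G-\mathcal G_+)\tilde\vartheta(s')\,ds'.$$
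The matrix $\mathcal G_+-\mu$ is bounded and has spectrum in the closed right half-plane. So the exponential is $O((1+s'-s)^n)$, and the solution of this Volterra equation is uniformly bounded and converges. The same construction at $\varepsilon=0$ gives Erpenbeck's $\vartheta^0$. If $\zeta^0=0$, the limit is the constant $\vartheta^0=\mathbf t_+(\omega)$.

Thus $\vartheta$ converges boundedly to $a\vartheta^0$ for some $a\in\mathbb C$. Passing to the limit in (7.4), separately in the layer and in the reaction zone, gives
$$a\Big(\vartheta^0(0)\cdot\mathbf j_N(\omega)+\int_0^\infty\vartheta^0\cdot\partial_s(\omega_0F_0+i\omega_1F_2)(\mathcal P)\,ds\Big)=0 .$$

If $\zeta^0=0$, the bracket is $\mathbf t_+\cdot\mathbf j_+\neq0$. Otherwise, (0.3) and the profile equation $A_1\mathcal P_s=R(\mathcal P)$ give
$$(\vartheta^0\cdot R)_s=\vartheta^0\cdot\partial_s(\lambda^0F_0+i\xi^0F_2).$$
The bracket is then $\mathcal V(\zeta^0)/|\zeta^0|\neq0$. In both cases $a=0$, and (9.3) follows.

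## 11. Large ZND frequencies

It remains to consider $h:=\varepsilon/r\to0$. Equation (9.2) reads
$$h\vartheta_s=G(Z,\omega',r,h)\vartheta+hf,\qquad G=r^{-1}\mathsf H(Z,r\omega',rh). \tag{11.1}$$
The matrix $G$ is smooth up to $r=0$. For $r=0$ and $f=0$, (11.1) is Erpenbeck's equation (0.3) at frequency $\omega'/h$.

We first localize (7.4). Let $\eta(x)=1-\sigma_0(x-r^{-1/2})$. On the support of $\eta$ we have $|\Theta|\le Ce^{\theta x_-/4}$, where $x_-=\max(-x,0)$, and the slow part of $\Xi'$ has $L^1$ norm $O(\varepsilon r^{-1/2})\to0$. The terms $\langle\Theta,[\mathcal L,\eta]\bar W'\rangle$ and $\langle g,(1-\eta)\bar W'\rangle$ are $O(\varepsilon+e^{-\theta r^{-1/2}})=o(r)$. So pairing $\mathcal L^t\Theta=g$ with $\eta\bar W'$ and using (7.3) gives
$$\Theta^0\cdot\mathbf j_N(\omega)=0. \tag{11.2}$$
By Lemma 7.2, $\Theta^0$ cannot be a nonzero multiple of $\mathbf t_N(\omega)$.

Suppose $\Re\omega_0>0$. Then $G$ is uniformly hyperbolic, and Theorem 16.1 applies in the variable $s/h$. It gives $\|\vartheta\|_Z^2=O(h)$, and shows that $\Theta^0$ lies in the stable subspace of the limit of $G$ at $Z=1$. That subspace is $\mathbb C\mathbf t_N$, so (9.3) holds.

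We may therefore assume $\omega_0=i\tau$, and by complex conjugation $\tau\ge0$.

### 11.1. Acoustic rays

Define
$$\mathfrak g(Z)=\frac{c^2}{e^2}(e\omega_1^2-\tau^2),\qquad\Sigma=\{(Z,k)\in[0,1]\times\mathbb R:\ k^2+\mathfrak g=0\},\qquad H=\varsigma\big(-k\partial_Z+\tfrac12\mathfrak g_Z\partial_k\big).$$
The field $H$ is tangent to $\Sigma$. It is the Hamilton field of the rays divided by $Z$, so the end $s=+\infty$ has become the ordinary boundary point $Z=0$.

By Assumption 1.3, $\mathfrak g$ has at most one zero, and that zero is simple. Thus $\Sigma$ is a union of at most two compact orbit segments of $H$, each possibly reduced to a point. We use $t$ as the parameter along them.

**Lemma 11.1 (Normal form).** *For $(\omega',r,h)$ near $(\omega,0,0)$, there is a smooth invertible substitution $\vartheta=\mathbb T(w,v)$, with $w\in\mathbb C^2$, under which (11.1) gives*
$$w_s=\frac1h\begin{pmatrix}\alpha&1\\Q&\alpha\end{pmatrix}w+\tilde f,\qquad|\tilde f|\le C(|f|+hZ|\vartheta|). \tag{11.3}$$
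*It has the following properties when $\Re\omega_0'>0$ and $(\omega',r,h)\to(\omega,0,0)$.*

(a) *We have $Q\to\mathfrak g$. With $N_1=Z$, $N_2=\Re\omega_0'/h$ and $N_3=r/h$,*
$$h^{-1}(\Re\alpha,\Im Q)=\sum_{j=1}^3N_j\,(a_j,b_j)(Z)+o(N_1+N_2+N_3),$$
*where $a_j,b_j$ are smooth and depend continuously on $\omega$.*

(b) *The functions $\mathfrak b_j=2a_jk+b_j$ satisfy $\mathfrak b_2>0$ and $\mathfrak b_3>0$ on $\Sigma$.*

(c) *Solutions in $H^1(0,\infty)$ satisfy $\sup|v|\le C(h\|w\|_Z+\|Z^{-1/2}f\|)$.*

Thus $\mathfrak b_1$ is the rate at which the reaction zone damps or amplifies a ray. The terms $\mathfrak b_2$ and $\mathfrak b_3$ are the damping due to $\Re\lambda$ and to viscosity.

At $Z=1$, the limit of $\mathbb T$ identifies $\mathbf t_N$ with $w=(1,-\sqrt{\mathfrak g(1)})$. If $\mathfrak g(1)=-k_0^2<0$, this is $(1,-ik_0)$ with $k_0>0$.

Put $J=\Im(\bar w_1w_2)$ and $P=|w_2|^2-\mathfrak g|w_1|^2$.

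**Lemma 11.2 (Multipliers).** *Let $\mathfrak a=\mathfrak a_0(Z)+2k\mathfrak a_1(Z)$ be real and smooth. Consider solutions $\vartheta\in H^1$ of (11.1) with $\vartheta(0)$ bounded, $\|Z^{-1/2}f\|\to0$, $\Re\omega_0'>0$ and $(\omega',r,h)\to(\omega,0,0)$. Assume one of the following.*

(a) *On $\Sigma$, $\mathfrak a>0$ and $H\mathfrak a+\mathfrak b_1\mathfrak a>0$.*

(b) *$r=0$, $N_2\to\varkappa>0$, and on $\Sigma$ we have $Z>0$ and $H\mathfrak a+(\mathfrak b_1+\varkappa\mathfrak b_2/Z)\mathfrak a>0$.*

*Then $\sup|v|\to0$, and for some $c_0>0$,*
$$\Phi_0(w(0))+c_0\|w\|_Z^2\le o(1),\qquad \Phi_0:=(\mathfrak a_0J+\mathfrak a_1P)\big|_{Z=1}. \tag{11.4}$$

Both lemmas are proved in Section 13.

Functions satisfying (a) always exist. On each orbit segment, take $\mathfrak a=a\exp\int(\pi-\mathfrak b_1)\,dt$, with any constant $a>0$ and any smooth function $\pi>0$. Extend $\mathfrak a$ smoothly, approximate it in $C^1$ by a polynomial in $(Z,k)$, and reduce modulo $k^2+\mathfrak g$. The result has the required form, and the strict inequalities on $\Sigma$ persist.

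When $\mathfrak g(1)=-k_0^2<0$, write $w=w_+(1,ik_0)+w_-(1,-ik_0)$. Then
$$\Phi_0=k_0\big(\mathfrak a(1,k_0)|w_+|^2-\mathfrak a(1,-k_0)|w_-|^2\big). \tag{11.5}$$

### 11.2. Trapped rays

Call $\omega$ *trapped* if the profile is of type I and $\mathfrak g(1)\le0\le\mathfrak g(0)$. Call it *regular* if both inequalities are strict. For trapped $\omega$, $\Sigma$ is a single segment running from $(1,k_0)$ to $(1,-k_0)$, with $k_0\geq0$. Put
$$\Gamma=\int_\Sigma\mathfrak b_1\,dt,\qquad \phi_*=\frac{\tanh(\Gamma/2)}{2k_0},\qquad\mathbb D(\omega)=\{w\ne0:\ (J+\phi_*P)|_{Z=1}\le0\}.$$
For $k_0>0$ this set is $\{|w_+|^2\le e^{-\Gamma}|w_-|^2\}$.

As $k_0\to0$, the transit time is asymptotic to $4k_0/(\varsigma|\mathfrak g_Z|)$. So $\phi_*$ extends continuously to $k_0=0$, with value $\mathfrak b_1/(\varsigma|\mathfrak g_Z|)$ at $(1,0)$. The form $J+\phi_*P$ is always nondegenerate and indefinite.

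**Lemma 11.3.** *If $\omega$ is trapped, then $\mathbb T(w,0)\cdot\mathbf j_N(\omega)\ne0$ for all $w\in\mathbb D(\omega)$. Here $\mathbb T$ is evaluated at $Z=1$, $\omega'=\omega$, $r=h=0$.*

*Proof.* **1.** Let $\omega$ be regular. Consider Erpenbeck's solution at the frequency $h^{-1}\omega+(\lambda',0)$, where $\Re\lambda'>0$. Let $\lambda'$ converge as $h\to0$, with $\Re\lambda'\to\varkappa>0$. Put $\Gamma'=\int_\Sigma\mathfrak b_2Z^{-1}dt>0$.

For small $\eta>0$, apply Lemma 11.2(b) to approximations of the two functions
$$\mathfrak a=\pm\exp\Big(\pm\eta t-\int_0^t(\mathfrak b_1+\varkappa\mathfrak b_2/Z)\,dt'\Big).$$
By (11.5), the two signs bound $|w_+/w_-|$ at $s=0$ from above and from below. Letting $\eta\to0$, we get
$$|w_+/w_-|\to e^{-(\Gamma+\Gamma'\Re\lambda')/2},\qquad |v|/|w|\to0,$$
locally uniformly in $\Re\lambda'>0$.

**2.** Compute $w_\pm$ with the limiting value of $\mathbb T$. Then $w_+/w_-$ is holomorphic in $\lambda'$. By Montel's theorem, a subsequence converges to a holomorphic function with the modulus just found. This function must be $e^{i\varpi}e^{-(\Gamma+\Gamma'\lambda')/2}$ for some real $\varpi$. Its range is the punctured disc of radius $e^{-\Gamma/2}$.

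Hence every direction $\mathbb T(w,0)$ with $w\in\mathbb D(\omega)$ is a limit of directions of $\vartheta^0(0,\zeta)$, taken along frequencies with $\Re\lambda>0$, $|\zeta|\to\infty$ and $\zeta/|\zeta|\to\omega$. By (0.4) and (1.1),
$$|\mathbb T(w,0)\cdot\mathbf j_N(\omega)|\ge c_1|\mathbb T(w,0)|,$$
with $c_1>0$ independent of $\omega$.

**3.** If $\omega$ is trapped but not regular, use the same $\mathbb T$ for the nearby regular directions. The sets $\mathbb D$ vary continuously, so the inequality passes to the limit. ∎

### 11.3. End of the proof of Proposition 4.1

Lemma 11.2(a) gives $v\to0$. So $\Theta^0=\mathbb T(w^0,0)$, where $w^0=\lim w(0)$. By (11.4), $\Phi_0(w^0)\le0$ for every $\mathfrak a$ as in (a), and (9.3) follows if $w^0=0$.

Suppose $w^0\neq0$. By (11.2), $w^0$ is not parallel to $(1,-\sqrt{\mathfrak g(1)})$. There are four cases.

**1. $\mathfrak g(1)>0$.** Near $s=0$, the function $\tilde w=w_2+\sqrt Q\,w_1$ satisfies
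$$\tilde w_s=h^{-1}(\alpha+\sqrt Q)\tilde w+O(|w|+|\tilde f|),$$
with $\Re(\alpha+\sqrt Q)$ bounded below by a positive constant. The norm $\|w\|_Z$ is bounded, by (11.4). Cutting off and integrating backward gives $\tilde w(0)=O(h^{1/2})$. So $w^0$ is parallel to the excluded vector, a contradiction.

**2. $\mathfrak g<0$ on $[0,1]$.** The points $(1,\pm k_0)$ lie on different segments, so $\mathfrak a(1,k_0)/\mathfrak a(1,-k_0)$ can be made arbitrarily large. Since $w^0_+\ne0$, (11.5) gives $\Phi_0(w^0)>0$.

**3. Type D and $\mathfrak g(1)=0$.** At $(1,0)$ we have $H\mathfrak a=\varsigma\mathfrak g_Z\mathfrak a_1$, with $\mathfrak g_Z>0$. Taking $\pi$ large there makes $\mathfrak a_1(1)/\mathfrak a_0(1)$ arbitrarily large. Now $\Phi_0=\mathfrak a_0J+\mathfrak a_1|w_2|^2$ and $w_2^0\ne0$, so $\Phi_0(w^0)>0$.

**4. $\omega$ is trapped.** Taking $\pi$ small makes $\mathfrak a_1(1)/\mathfrak a_0(1)$ arbitrarily close to $\phi_*$. This follows from (11.5) if $k_0>0$, and from $H\mathfrak a=\varsigma\mathfrak g_Z\mathfrak a_1$ if $k_0=0$. So $w^0\in\mathbb D(\omega)$, which contradicts (11.2) and Lemma 11.3.

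Each case is impossible. This proves (9.3), and with it Proposition 4.1. ∎

# Part 4. Proofs for Part 2

## 12. Energy estimates

*Proof of Proposition 5.1.* The computations are justified by mollification in the usual way.

**1. The $L^2$ inequality.** Let $V_t=L^0V+f$. The matrix $\mathsf S=\operatorname{diag}(\bar p_\rho/\bar\rho,\ \bar\rho I,\ \bar\rho/\bar T,\ \bar\rho)$ symmetrizes the first-order part of (5.1). Derivatives of the coefficients produce terms $O(\chi)|V|(|V|+|\nabla V_*|)$, which are absorbed if $K_0$ is large. Thus
$$\frac d{dt}\int\mathsf SV\cdot V+c_0\mathcal D_0\le C\int(|f|+\varepsilon\sigma|V_z|)\,|V|. \tag{12.1}$$
The equation for $V_z$ is closed, and the same computation for it alone has no reaction term on the right. With $\mathsf m^2=\|V(0)\|^2+\|f\|_Y\|V\|_{X^1}$, (5.3) therefore gives
$$\|\nabla V_z\|_{L^2L^2}+\|\chi^{1/2}V_z\|_{L^2L^2}\le C\mathsf m .$$

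**2. The heat release.** The function $\mathsf z=\sigma V_z$ vanishes on $x=x_1/\varepsilon$. For $x>x_1/\varepsilon$ it solves
$$\bar\rho\,\mathsf z_t+m\mathsf z_x-D\Delta\mathsf z+\varepsilon\varphi_+\bar\rho\,\mathsf z=F,\qquad F=\bar\rho\sigma f_z+O(\chi)V_z+O(\chi)\partial_xV_z .$$
By Step 1, $\|F\|_Y\le C(\|f\|_Y+\mathsf m)$.

Consider the homogeneous Dirichlet problem for this equation. Multiplying by $|\mathsf z|^{p-2}\mathsf z$ shows that its solutions decay like $e^{-\varepsilon\varphi_+t}$ in $L^p(\bar\rho\,dx\,dy)$. Multiplying by $e^{\beta\varepsilon x}\mathsf z$ and using (4.1) shows that they decay like $e^{-\varepsilon\varphi_+t/4}$ in $\chi^{1/2}L^2$.

By Duhamel's formula and Young's inequality in $t$, the map $F\mapsto\varepsilon\mathsf z$ is bounded on each of the three summands of $Y$. The initial data contribute at most $C\|V(0)\|$ to $\|\varepsilon\mathsf z\|_{L^1L^2}$. Hence $\|\varepsilon\sigma V_z\|_Y\le C(\|f\|_Y+\mathsf m)$.

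Insert this in (12.1) and use (5.3). For every $\eta>0$ we obtain
$$\sup_t\|V\|^2+\int\mathcal D_0\,dt\le\eta\|V\|_{X^1}^2+C_\eta\big(\|V(0)\|^2+\|f\|_Y^2\big). \tag{12.2}$$

**3. Derivatives.** Let $V$ solve $V_t=LV+f$ or $V_t=L^0V+f$. Put $a=\exp(-K_1\int_{-\infty}^x\chi)$, which is bounded above and below. For $1\le j\le k$ define
$$\mathcal F_j=\sum_{|\alpha|=j}\int a\,\mathsf S\,\partial^\alpha V\cdot\partial^\alpha V,\qquad\mathcal K_j=\sum_{|\alpha|=j-1}\int\partial^\alpha V_{\mathbf u}\cdot\nabla\partial^\alpha V_\rho .$$

In $\dot{\mathcal F}_j$, the terms quadratic in $\nabla^jV_\rho$ are at most $\int a\chi(C-c_0K_1)|\nabla^jV_\rho|^2$, with $C$ independent of $K_1$. Here we use $\bar u>0$. Fix $K_1$ large. Apart from the forcing, every other term containing $\nabla^jV_\rho$ carries a factor $O(\chi)$, and is absorbed by Young's inequality. After one integration by parts in the terms containing $f_*$, we get
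$$\dot{\mathcal F}_j+c_0\|\nabla^{j+1}V_*\|^2\le C\mathcal D_{j-1}+C\big(\|f_\rho\|_{H^j}+\|f_*\|_{H^{j-1}}\big)\mathcal D_j^{1/2}.$$

In $\dot{\mathcal K}_j$, integrate by parts the term containing $\partial_tV_\rho$. The pressure term then gives
$$\dot{\mathcal K}_j+c_0\|\nabla^jV_\rho\|^2\le C\big(\|\nabla^{j+1}V_*\|^2+\mathcal D_{j-1}+\|f\|^2_{H^{j-1}}\big).$$

Put $\mathcal E_k=\sum_{j\le k}\eta_1^j(\mathcal F_j+\eta_2\mathcal K_j)$, with $\eta_1\ll\eta_2\ll1$. Then $\mathcal E_k+C\|V\|^2\asymp\|V\|^2_{H^k}$, and
$$\dot{\mathcal E}_k+c_0\mathcal D_k\le C\big(\mathcal D_0+\|f_\rho\|^2_{H^k}+\|f_*\|^2_{H^{k-1}}\big). \tag{12.3}$$

For $k=3$, the additional term $\mathbf b\cdot\nabla V_\rho$ contributes at most $C\|\mathbf b\|_{H^3+W^{3,\infty}}\mathcal D_3$. To see this, commute $\partial^\alpha$ with $\mathbf b$, and integrate $\mathbf b\cdot\nabla|\partial^\alpha V_\rho|^2$ by parts. The contribution is absorbed when $\mathbf b$ is small.

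**4. Conclusion.** Part (a) follows from (12.2) and (12.3).

For (b), apply (12.2) with $(L-L^0)V$ and the transport term included in the forcing. By (5.2) and interpolation, for any $\eta'>0$,
$$\|(L-L^0)V\|_Y\le\eta'\|V\|_{X^1}+C_{\eta'}\|\chi^{1/2}V\|_{L^2L^2}.$$
Choose $\eta'$ after $\eta$, and combine with (12.3).

For (c), note that (12.1) and (12.3) hold for each transverse Fourier mode. Apply them to $e^{\lambda t}U$, and put $\mathsf G=\|G\|+\|\nabla G_\rho\|$. The first gives $\Re\lambda\|U\|^2+\mathcal D_0\le C(\|U\|^2+\mathsf G^2)$. The second then gives $\mathcal D_1\le C(\|U\|^2+\mathsf G^2)$. The equation itself shows that
$$|\zeta|^2\|U\|^2\le C(\mathcal D_1+\|U\|^2+\mathsf G^2),$$
and (c) follows for $|\zeta|$ large. ∎

# Part 5. Proofs for Part 3

## 13. The normal form and the multipliers

*Proof of Lemma 11.1.* **1. Block form.** At $r=h=0$, the eigenvalues of $G$ are $\mu_\pm$ and the semisimple eigenvalue $\omega_0'/u$. An acoustic eigenvalue equals $\omega_0'/u$ only if $\omega_0'^2=u^2\omega_1'^2$, which does not happen near $\omega$. So the two groups are separated.

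By (14.3), $\mathbf t$ is affine in $\mu$. The vector $\partial_\mu\mathbf t$ lies in the acoustic plane and is never an eigenvector. Using it as a cyclic vector, we conjugate $G$ smoothly to block diagonal form, with acoustic block as in (11.3).

Since $Z_s=O(Z)$, the $s$-derivative of this conjugator adds a smooth term $O(hZ)$ to $G$. A second conjugation, of the form $I+O(hZ)$, restores the block form up to $O(h^2Z)$. This gives (11.3), together with
$$v_s=h^{-1}M_cv+O(|f|+hZ|\vartheta|).$$

At $r=h=0$,
$$\alpha=-u\omega_0'/e,\qquad Q=c^2(\omega_0'^2+e\omega_1'^2)/e^2. \tag{13.1}$$
The numbers $\alpha$ and $Q$ are determined by the eigenvalues of the acoustic block. At $Z=0$ these are eigenvalues of the inert gas system, and do not depend on $h$. So $\alpha$ and $Q$ differ from their values at $h=0$ by $hZ$ times smooth functions. At $h=0$, both $\Re\alpha$ and $\Im Q$ vanish when $\Re\omega_0'=r=0$. Taylor's formula gives (a).

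**2. Signs.** If $\Sigma$ is nonempty, then $\tau>0$, and $|k|\le c\tau/e$ on $\Sigma$. So (13.1) gives
$$\mathfrak b_2=\frac2{e^2}(c^2\tau-uek)>0 .$$

Now set $h=0$ and let $\mathsf d(\mu)=(\mu-\alpha)^2-Q$. Fix $(Z,k)\in\Sigma$ and the imaginary number $\mu=-iu\tau/e+ik$. At the limiting parameters,
$$\Im\,\partial_{\omega_0}\mathsf d=-\mathfrak b_2,\qquad\Im\,\partial_r\mathsf d=-\mathfrak b_3.$$
By (14.2), $\mathsf d(\mu)$ vanishes along the curve $\omega_0'=i\tau-\tfrac12r\delta_a(|\mu|^2+\omega_1^2)+O(r^2)$, where $\delta_a>0$. Differentiating in $r$ gives
$$\mathfrak b_3=\tfrac12\delta_a(|\mu|^2+\omega_1^2)\,\mathfrak b_2>0.$$

**3. The convective block.** Write
$$M_c=\frac{\omega_0'}{u}I+r(M_r(Z)+o(1))+h(M_h(Z)+o(1)).$$
By (14.2), the eigenvalues of $M_r$ are $\delta_j(\tau^2/u^2+\omega_1^2)/u$, $j=2,3,4$, and so are positive.

At $Z=0$, the vector $e_z$ is an eigenvector of $M_r$. The matrix $M_h(0)$ is the compression of $-A_1^{-t}dR^t$. It has range $\mathbb Ce_z$, and has eigenvalue $\varphi_+/u_+$ on that line. So $M_r(0)$ and $M_h(0)$ are triangular in a common basis, with positive and nonnegative diagonals respectively.

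Fix $0<\eta<\frac14\lim\beta$. Rescaling the basis gives a Hermitian $S(0)>0$ with
$$\Re(S(0)M_r(0))>0,\qquad\Re(S(0)M_h(0))\ge-\tfrac12\eta S(0).$$
For each $Z$, the positive matrices $S$ with $\Re(SM_r(Z))>0$ form a nonempty open convex set, by Lyapunov's theorem. A partition of unity therefore extends $S(0)$ to a smooth family $S(Z)$ of such matrices.

The function $\mathsf y=(v^*Sv)^{1/2}$ then satisfies
$$\mathsf y_s\ge-(\eta+CZ)\mathsf y-C(|f|+hZ|w|).$$
For fixed parameters, $M_c|_{Z=0}$ has only unstable eigenvalues, by Lemma 7.1(c), or directly if $r=0$. Since $v$ is bounded, integration from infinity shows that $Z^{-1/2}v\in L^2$. So $e^{\eta s}\mathsf y\to0$ along a sequence, and
$$\mathsf y(s)\le C\int_s^\infty e^{\eta(s'-s)}(|f|+hZ|w|)\,ds'.$$
The Cauchy–Schwarz inequality gives (c). ∎

*Proof of Lemma 11.2.* **1. Identities.** In this step, replace $\mathfrak g$ by $\Re Q$ in the definition of $P$. Put
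$$K=\Re(\bar w_1w_2),\qquad I=|w_2|^2+\Re Q\,|w_1|^2.$$
Up to errors $O(h|\tilde f||w|)$, (11.3) gives
$$
\begin{aligned}
hJ_s&=2\Re\alpha\,J+\Im Q\,|w_1|^2,\\
hP_s&=2\Re\alpha\,P+2\Im Q\,J-h(\Re Q)_s|w_1|^2,\\
hK_s&=2\Re\alpha\,K+I .
\end{aligned}
$$
Let
$$\Phi=\mathfrak a_0J+\mathfrak a_1P+h\Big(\sum_jN_j\mathfrak c_j(Z)\Big)K,$$
with smooth real functions $\mathfrak c_j$ to be chosen. The coefficient of $K$ tends to zero, because $hN_j\to0$. By Lemma 11.1(a),
$$\Phi_s=\sum_jN_j\mathcal Q_j+o(N_1+N_2+N_3)|w|^2+O(|\tilde f||w|). \tag{13.2}$$
Here, in terms of the limiting forms,
$$\mathcal Q_j=2a_j(\mathfrak a_0J+\mathfrak a_1P)+b_j(\mathfrak a_0|w_1|^2+2\mathfrak a_1J)+\mathfrak c_jI,$$
except that $\mathcal Q_1$ has the additional term $-\varsigma(\mathfrak a_0'J+\mathfrak a_1'P-\mathfrak a_1\mathfrak g_Z|w_1|^2)$.

For $(Z,k)\in\Sigma$ and $w=(1,ik)$, we have $J=k$, $P=2k^2$ and $I=0$. At such $w$, therefore,
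$$\mathcal Q_1=H\mathfrak a+\mathfrak b_1\mathfrak a,\qquad\mathcal Q_2=\mathfrak b_2\mathfrak a,\qquad\mathcal Q_3=\mathfrak b_3\mathfrak a . \tag{13.3}$$

**2. Choice of $\mathfrak c_j$.** Let $\mathcal Q$ be a real combination of $J$, $|w_1|^2$ and $|w_2|^2$ that is positive at $(1,ik)$ whenever $k^2+\mathfrak g=0$. We claim that $\mathcal Q+\mathfrak cI$ is positive definite for some real $\mathfrak c$.

If $\mathfrak g\ge0$, any large $\mathfrak c$ works. If $\mathfrak g<0$, then $\mathcal Q$ is a combination of $J$, $P$ and $I$, and we choose $\mathfrak c$ to cancel $I$. What remains is diagonal in the basis $(1,\pm ik)$, with positive entries. This proves the claim.

The admissible $\mathfrak c$ form an open interval, so a partition of unity gives a choice that is smooth in $Z$.

**3. Conclusion.** In case (a), (13.3) and Lemma 11.1(b) allow us to make all three forms $\mathcal Q_j$ positive definite on $0\le Z\le1$. In case (b), we make $Z\mathcal Q_1+\varkappa\mathcal Q_2$ positive definite by the choice of $\mathfrak c_2$. Positivity persists on a slightly larger interval, which contains $Z(0)$.

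In either case, (13.2) gives $\Phi_s\ge2c_0Z|w|^2-C|\tilde f||w|$. By (11.3) and Lemma 11.1(c),
$$\|Z^{-1/2}\tilde f\|\le Ch\|w\|_Z+o(1).$$
Integrating over $(0,\infty)$ gives (11.4). Hence $\|w\|_Z$ is bounded, and $\sup|v|\to0$. ∎

# Part 6. Appendices

## 14. Constant states

Put
$$\delta_1=\frac{2\mu_1+\mu_2}{\rho},\qquad\delta_2=\frac{\kappa}{\gamma\rho},\qquad\delta_3=\frac{\mu_1}{\rho},\qquad\delta_4=\frac D\rho .$$
For solutions $e^{\mu x}$ of the transposed system, let $\Lambda=\lambda-u\mu$ and $\Delta=\mu^2-\xi^2$. Eliminating density and temperature from the longitudinal equations gives the dispersion relation
$$(\Lambda-\delta_3\Delta)^{d-1}\Big[\Lambda(\Lambda-\delta_1\Delta)(\Lambda-\gamma\delta_2\Delta)-c^2\Delta(\Lambda-\delta_2\Delta)\Big](\Lambda-\delta_4\Delta+\varpi)=0 . \tag{14.1}$$
Here $\varpi=0$ without reaction, and $\varpi=\varepsilon\varphi_+$ at $W_+$ with reaction.

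For small roots with $\varpi=0$, wherever the acoustic and convective roots are separated, (14.1) gives respectively
$$\big(\Lambda-\tfrac12\delta_a\Delta\big)^2=c^2\Delta+O(r^4),\qquad \Lambda=\delta_j\Delta+O(r^3)\quad(j=2,3,4), \tag{14.2}$$
where $\delta_a=\delta_1+(\gamma-1)\delta_2$.

*Proof of Lemma 7.1.* (a) If $\mu$ is imaginary, then $\Re\Lambda\ge0$ and $\Delta\le0$. For $\Delta<0$, the Routh–Hurwitz test shows that the cubic in (14.1) has only roots with $\Re\Lambda<0$, and the linear factors do not vanish. For $\Delta=0$, the relation forces $\zeta=0$. The count is constant because the set of parameters is connected.

(b) At $\zeta=0$, $\varpi=0$, the nonzero roots are $-u/\delta_3$, $-u/\delta_4$, and the two roots of
$$\gamma u\delta_1\delta_2\,\mu^2+\big(u^2\delta_1+(\gamma u^2-c^2)\delta_2\big)\mu+u(u^2-c^2)=0 .$$
This gives the stated signs. For $\varpi>0$, the last factor of (14.1) has one root of each sign. Semisimplicity holds because there are $n$, respectively $n-1$, independent constant solutions.

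(c) The small roots of the gas factors, divided by $r$, depend continuously on $(\omega',r)$ up to $r=0$. For $\Re\omega_0'>0$ they are never imaginary, and at $r=0$ only $\mu_-$ is stable. By connectedness exactly one is stable, and for $(\omega',r)$ near $(\omega,0)$ it lies in any prescribed disc about $\mu_-(\omega)$. The reactant factor has no small stable root.

Finally, $\omega_0-u\mu_-=c(c\omega_0+u\mathsf s)/e\neq0$. So an Euler mode with exponent $\mu_-$ is determined by its pressure, and the null space is one-dimensional. This forces the convergence of the eigenvector. ∎

*Proof of Lemma 7.2.* Let $\mu=\mu_-$ and $\Lambda=\omega_0-u\mu$, evaluated at the downstream state. Combining the pressure and velocity equations shows that $\mathbf t$ acts on the mass, momentum and energy components of a vector $\mathbf R$ by
$$\mathbf t\cdot\mathbf R=(\gamma-1)\Lambda\big(R_E-uR_1+\tfrac12u^2R_\rho\big)+c^2\mu(R_1-uR_\rho)-ic^2\omega_1R_2 . \tag{14.3}$$
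For $\mathbf t_+$, replace $R_E$ by $R_E+qR_z$.

In both cases the jump conditions give
$$R_\rho=\omega_0[\rho],\qquad R_1=0,\qquad R_2=i\omega_1[p],\qquad[p]=uu_-[\rho],$$
and the energy entry equals $\omega_0\big((\frac{c^2}{\gamma-1}+\frac{u^2}2)[\rho]-[p]\big)$. Here $[\rho]\neq0$, because $u/c$ is determined by $\rho$ and the mass and momentum fluxes, and differs on the two sides.

Substitute $\Lambda=c(c\omega_0+u\mathsf s)/e$ and $\omega_1^2=(\mathsf s^2-\omega_0^2)/e$, and use $c^2-\gamma u(u_--u)=\gamma p_-/\rho$. This gives
$$\mathbf t\cdot\mathbf j=\frac{c^2[\rho]}{e}\Big(\frac{\gamma p_-}{\rho}\,\omega_0^2+\frac uc\Big(\frac{\gamma p_-}\rho+e+uu_-\Big)\omega_0\mathsf s+uu_-\mathsf s^2\Big).$$
All three coefficients are positive, so the quadratic vanishes only when $\Re(\mathsf s/\omega_0)<0$. But $\Re(\mathsf s/\omega_0)\ge0$ when $\omega_0\ne0$, and $\mathsf s\neq0$ when $\omega_0=0$. ∎

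## 15. The viscous profile

The following is the geometric construction of [GS], stated in the form we use. Expansions to all orders are given in [W].

**Proposition 15.1.** *Under Assumptions 1.1 and 1.3, for small $\varepsilon$ there is a strong detonation $\bar W^\varepsilon$ that tends to $\hat W$ locally uniformly, with derivatives, as $\varepsilon\to0$. For any fixed order of smoothness there are functions $\mathcal P(Z,\varepsilon)$ and $\varsigma(Z,\varepsilon)>0$, with $\mathcal P(Z,0)=\mathcal P(Z)$ and $\mathcal P(0,\varepsilon)=W_+$, and a solution of $Z_s=-\varsigma Z$ with $Z(0)\to1$, such that*
$$\bar W^\varepsilon-W_-=O(e^{4\theta x})\quad(x\le0),\qquad\bar W^\varepsilon-\mathcal P(Z(\varepsilon x),\varepsilon)=O(e^{-4\theta x})\quad(x\ge0),$$
*uniformly in $\varepsilon$ and with derivatives. The rate $\beta=\varsigma(0,\varepsilon)$ satisfies $m\beta+D\varepsilon\beta^2=\rho_+\varphi_+$.*

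*Proof.* With $Z=z-Dz'/m$, $\rho=m/u$ and $\mu_0=2\mu_1+\mu_2$, the steady equations become
$$
\begin{aligned}
\mu_0u'&=m(u-u_-)+p-p_-,\\
\kappa T'+\mu_0uu'&=m(E-E_-)+pu-p_-u_-+qm(Z-1),\\
Dz'&=m(z-Z),\qquad mZ'=-\varepsilon\rho\varphi z .
\end{aligned}
$$
At $\varepsilon=0$ the ZND curve consists of equilibria. By Lemma 7.1(b) it is normally hyperbolic, with one stable direction. Theorem 16.3 gives the slow curve $\mathcal P(Z,\varepsilon)$, which contains $W_+$, and its two-dimensional stable manifold. On the slow curve $z$ vanishes at $Z=0$, so the slow flow has the stated form.

The unstable manifold of $W_-$ is three-dimensional. At $\varepsilon=0$ it is open in $\{Z=1\}$, and it meets the stable manifold transversally along $\hat W$. The intersection persists for small $\varepsilon$. The estimates express uniform exponential convergence along the stable fibers, and at $W_-$. Linearizing the reactant equation at $W_+$ gives the equation for $\beta$. ∎

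## 16. Classical ODE results used

**Theorem 16.1 (Dichotomies; [C], Lectures 4 and 6).** *Let $\mathcal K$ be a compact set of hyperbolic matrices. There is $\eta>0$ with the following property. Let $\mathbb A(x)$ be bounded on $[0,\infty)$. Suppose that for $x\ge x_0$ it lies within $\eta$ of a $\mathcal K$-valued function whose derivative is at most $\eta$. Then $X'=\mathbb AX$ has an exponential dichotomy on $[0,\infty)$. The rate depends only on $\mathcal K$, and the constant only on $\mathcal K$, $x_0$ and $\sup|\mathbb A|$.*

We use two consequences for $X'=\mathbb AX+F$. There is a solution with $\|X\|_{H^1}\le C\|F\|$. Also, every $L^2$ solution satisfies $\|\mathsf wX\|\le C(|X(0)|+\|\mathsf wF\|)$, for any weight with $\mathsf w(0)\asymp1$ and $\mathsf w(x)\le Ce^{\theta|x-x'|}\mathsf w(x')$, provided $\theta$ is smaller than the rate.

**Theorem 16.2 (Conjugation; [MZ], Lemma 2.6).** *Let $\mathbb A(x,\zeta)$ depend smoothly on $\zeta$, and converge exponentially as $x\to+\infty$, uniformly near $\zeta=0$. Then there is a matrix $M(x,\zeta)$, continuous in $\zeta$ near $0$, bounded together with its inverse, and tending exponentially to $I$, such that $X=M\tilde X$ transforms $X'=\mathbb AX$ into $\tilde X'=\mathbb A(+\infty,\zeta)\tilde X$ on $x\ge0$.*

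**Theorem 16.3 (Slow manifolds; [F]).** *Suppose a smooth system depending on parameters has, at parameter zero, a compact normally hyperbolic manifold of equilibria, possibly with boundary. For every $k$ and all small parameters, it has a locally invariant manifold nearby, of class $C^k$ jointly with the parameters, which contains all nearby equilibria. This manifold has a $C^k$ stable manifold, foliated by fibers along which solutions approach solutions on the slow manifold at a uniform exponential rate.*
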